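# Approximately amenable C\*-algebras are nuclear

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every approximately amenable C\*-algebra, and every pseudo-amenable C\*-algebra, is nuclear and therefore amenable. This answers a question of Ghahramani and Loy from 2004. It shows that Connes' theorem, that amenable C\*-algebras are nuclear, needs no bound on the approximate diagonal. We also prove that every approximately Connes-amenable von Neumann algebra is injective. As a consequence, the tensor product problem for approximate amenability has a complete solution for C\*-algebras.

## 1. Introduction

Let $A$ be a Banach algebra. It is *amenable* if every bounded derivation $D$ from $A$ into a dual Banach $A$-bimodule is inner [Jo]. Three weaker notions have been studied.

* $A$ is *approximately amenable* [GL04] if every such $D$ has the form $D(a)=\lim_i(a x_i-x_i a)$ for a net $(x_i)$ in the module.
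* $A$ is *approximately semi-amenable* [GL16, GL19] if every such $D$ has the form $D(a)=\lim_i(a x_i-y_i a)$.
* $A$ is *pseudo-amenable* [GZ] if there is a net $(m_i)$ in the projective tensor product $A\widehat\otimes A$ with $am_i-m_ia\to0$ and $\mu(m_i)a\to a$ for all $a\in A$. Here $\mu$ is the product map.

All limits are in norm, and the nets need not be bounded. Amenability is equivalent to the existence of a bounded net $(m_i)$ as in the last definition. For general Banach algebras the approximate notions are strictly weaker than amenability and behave worse. For instance, Ghahramani and Loy [GL16] showed that approximate amenability is not preserved by tensor products.

A C\*-algebra is amenable if and only if it is nuclear, by theorems of Connes [Co] (see also [BP]) and Haagerup [Ha]. Whether an approximately amenable C\*-algebra must be amenable was asked in [GL04, §9], and again in [GZ, §5] and [Zh10, Questions 16 and 17]. A positive answer was tentatively conjectured in [CGZ]. The question is restated in [Zh25] and, in September 2026, in [NZ].

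### Previous results

The following cases were known.

* The algebras $B(\ell^2)$ and $\prod_n M_n$ are not approximately amenable. This is due to Ozawa [Oz]; see [CGZ, §1].
* If $\Gamma$ is a discrete group and $C_r^*(\Gamma)$ is approximately amenable, then $\Gamma$ is amenable (Choi, Ghahramani and Zhang [CGZ]). Naderi and Zhang [NZ] extended this to certain discrete quantum groups, under a traciality assumption.
* An approximately amenable von Neumann algebra of type I is amenable (Zhang [Zh25]).

All these proofs use a trace.

### New results

We settle the question in general, with no assumption of separability or of a unit. On the algebraic tensor product $A\odot A$ of a C\*-algebra, let

$$\|m\|_h=\inf\Big\{\big\|\textstyle\sum x_jx_j^*\big\|^{1/2}\,\big\|\sum y_j^*y_j\big\|^{1/2}:\ m=\sum x_j\otimes y_j\Big\}$$

be the Haagerup norm. It is dominated by the projective norm.

**Theorem A.** *For a C\*-algebra $A$ the following are equivalent.*

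1. *$A$ is nuclear.*
2. *$A$ is amenable.*
3. *$A$ is approximately amenable.*
4. *$A$ is approximately semi-amenable.*
5. *$A$ is pseudo-amenable.*
6. *There is a net $(m_i)$ in $A\odot A$ with $\|am_i-m_ia\|_h\to0$ and $\|\mu(m_i)a-a\|\to0$ for all $a\in A$.*

The new assertion is that each of (3)–(6) implies (1).

A von Neumann algebra is *approximately Connes-amenable* [ES] if every weak\*-continuous derivation into a normal dual bimodule is a pointwise norm limit of inner derivations. Esslamzadeh and Shojaee [ES] characterized this property by approximate normal virtual diagonals. We identify it completely.

**Theorem B.** *A von Neumann algebra is approximately Connes-amenable if and only if it is injective.*

For a von Neumann algebra $N\subset B(H)$, let $\mathcal P(N)$ be the set of linear maps $\Phi:B(H)\to B(H)$ such that

$$\Phi(1)=1,\qquad \Phi(xTy)=x\Phi(T)y\quad(x,y\in N,\ T\in B(H)).$$

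No positivity or continuity is required. Theorem A follows from the fact that non-nuclearity is always witnessed by one finite, exact identity.

**Theorem C.** *A C\*-algebra $A$ is not nuclear if and only if there are a nondegenerate representation $\pi:A\to B(H)$, elements $a_1,\dots,a_n\in A$, trace-class operators $\sigma_1,\dots,\sigma_n$, and $T_1,\dots,T_n\in B(H)$ such that*

$$\sum_{k=1}^n\operatorname{Tr}\big(\sigma_k\,[\pi(a_k),\Phi(T_k)]\big)=1\qquad\text{for every }\Phi\in\mathcal P(\pi(A)').\tag{1.1}$$

Section 6 gives consequences, including answers for C\*-algebras to the tensor product questions of [GL16].

### Outline of the proof

The classical proof takes a weak\* limit of a bounded approximate diagonal, passes to the weak closure of $A$, and treats type III algebras by their continuous decomposition. For an unbounded net there is no limit. Moreover, any approximation error is multiplied by the uncontrolled norms of the net. We use two tools instead.

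The first (Lemma 2.1) turns an almost invariant self-adjoint extension of a normal state into an almost invariant positive extension. Its estimates do not depend on the norm of the extension, and it works in every type. It gives a finite identity for non-injective von Neumann algebras (Proposition 3.1).

The second (Proposition 4.1) transfers that identity to a weakly dense C\*-subalgebra with no error. When no trace is available, every commutator of an element of the factor with a trace-class operator is a sum of three commutators of elements of the subalgebra with trace-class operators.

### Notation and standard facts

We write $S_1(H)$ for the trace class, and $\|\cdot\|_1$ and $\|\cdot\|_2$ for the trace and Hilbert–Schmidt norms. Inner products are linear in the first variable. We use the following facts.

**(F1)** *Sakai's Radon–Nikodym theorem* [KR, §7.3]. If $\varphi\le\psi$ are normal positive functionals on a von Neumann algebra $N$, there is $g\in N$ with $0\le g\le1$ and $\varphi(z)=\psi(gzg)$ for all $z\in N$.

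**(F2)** *Modular theory* [Ta, Chapters VI–IX]. Let $P$ be a von Neumann algebra with a cyclic and separating vector $\xi$ and modular conjugation $J$. Then:

* $JPJ=P'$ and $J\xi=\xi$.
* The elements $z\in P$ with $Jz\xi\in P\xi$ and $Jz^*\xi\in P\xi$ are weakly dense in $P$. They include the entire elements of the modular group.
* Every normal positive functional on $P'$ is the vector functional of some $\eta$ with $J\eta=\eta$.
* If $\xi$ is a trace vector for $P'$, then $Ja\xi=a^*\xi$ for all $a\in P'$.

**(F3)** *Injectivity* [Bl, §§IV.2–IV.3]. A von Neumann algebra $M\subset B(H)$ is injective if and only if there is a norm-one projection of $B(H)$ onto $M$. Such a projection is an $M$-bimodule map. Injectivity passes to isomorphic algebras, commutants and direct products. If $M$ is injective, the product map $M\odot M'\to B(H)$ is continuous for the minimal C\*-norm. Every representation of a nuclear C\*-algebra generates an injective von Neumann algebra.

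**(F4)** *Comparison* [KR, §6.3]. In a factor, every $\sigma$-finite projection is subequivalent to every infinite projection.

**(F5)** *Kaplansky density* [Ta, §II.4]. The unit ball of a nondegenerate C\*-algebra $A\subset B(H)$ is strong\* dense in the unit ball of $A''$.

**(F6)** *Cohen–Hewitt factorization* [Da, §2.9]. Let $A$ have a bounded approximate identity $(u_i)$, and let $X$ be a Banach right $A$-module with $xu_i\to x$ for all $x\in X$. Then every element of $X$ has the form $xb$ with $x\in X$ and $b\in A$.

## 2. Making an extension positive

Let $N\subset B(H)$ be a von Neumann algebra with a normal state $\varphi$. An operator $h\in S_1(H)$ *represents* $\varphi$ if $\operatorname{Tr}(hz)=\varphi(z)$ for all $z\in N$. A finite family $\mathbf c=(c_j)$ in $N$ is *stationary* if

$$\sum_jc_j^*c_j=1,\qquad \sum_j\varphi(c_j^*zc_j)=\varphi(z)\quad(z\in N).$$

For a finite family $\mathbf c$ in $N$ and for $x,y\in N$, define operators on $S_1(H)$ by

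$$L_{\mathbf c}(h)=\sum_jc_jhc_j^*-h,\qquad L_{x,y}(h)=xh-hy^*.$$

**Lemma 2.1.** *Let $h=h^*\in S_1(H)$ represent $\varphi$. There are a positive $\rho\in S_1(H)$ representing $\varphi$ and a seminorm $\kappa$ on $N$ with the following properties.*

*(a) For all $x,y\in N$,*
$$\|L_{x,y}(\rho)\|_1\le\|L_{x,y}(h)\|_1+\kappa(x)+\kappa(y).$$

*(b) If $\mathbf c$ is stationary and $\delta:=\|L_{\mathbf c}(h)\|_1\le1$, then $\kappa(c_j)\le5\delta^{1/4}$ for every $j$.*

The essential point is that $\|h\|_1$ does not occur in these estimates.

*Proof.* Write $h=h_+-h_-$ for the Jordan decomposition. Let $e$ be the support projection of $h_+$, and put $\zeta=h_+^{1/2}$. Using the Hilbert–Schmidt inner product, define

$$\psi(z)=\operatorname{Tr}(h_+z)=\langle z\zeta,\zeta\rangle\qquad(z\in N).$$

Then $\varphi\le\psi$. By (F1) there is $g\in N$ with $0\le g\le1$ and $\varphi=\psi(g\,\cdot\,g)$. Set

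$$\rho=gh_+g,\qquad\kappa(x)=\|xg\zeta-gex\zeta\|_2 .$$

Then $\rho$ is positive and represents $\varphi$. In particular $\|g\zeta\|_2=1$.

(a) Since $he=eh=\zeta^2$, expanding the right-hand side verifies that

$$x\rho-\rho y^*=(xg\zeta-gex\zeta)\,\zeta g+ge\,(xh-hy^*)\,eg-g\zeta\,(yg\zeta-gey\zeta)^*.$$

The three terms have trace norms at most $\kappa(x)$, $\|L_{x,y}(h)\|_1$ and $\kappa(y)$, respectively.

(b) Put

$$\Gamma(z)=\sum_jc_j^*zc_j,\qquad r_j=(1-e)c_j\zeta,\qquad d=\Big(\sum_j\|[g,c_j]\zeta\|_2^2\Big)^{1/2}.$$

*The vectors $r_j$ are small.* Let $Q=\sum_jec_jh_-c_j^*e\ge0$. Then

$$\sum_j(ec_j\zeta)(ec_j\zeta)^*=h_++Q+eL_{\mathbf c}(h)e.\tag{2.1}$$

Since $\sum c_j^*c_j=1$, the left side has trace $\operatorname{Tr}h_+-\sum_j\|r_j\|_2^2$. Hence

$$\sum_j\|r_j\|_2^2+\operatorname{Tr}Q\le\delta.\tag{2.2}$$

*An upper bound for $\psi(\Gamma(g))-\psi(g)$.* Multiply (2.1) by $g$ and take traces. By (2.2),

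$$\sum_j\langle g(c_j\zeta-r_j),\,c_j\zeta-r_j\rangle\le\psi(g)+2\delta .$$

The left side is at least $\psi(\Gamma(g))-2\sum_j\|gc_j\zeta\|_2\|r_j\|_2$. Also $\sum_j\|c_jg\zeta\|_2^2=1$, so $(\sum_j\|gc_j\zeta\|_2^2)^{1/2}\le1+d$. By Cauchy–Schwarz and (2.2),

$$\psi(\Gamma(g))-\psi(g)\le2\delta+2\sqrt\delta\,(1+d).\tag{2.3}$$

*A lower bound for the same quantity.* For $t>0$ let $g_t=g+t1$. Stationarity gives

$$\varphi(\Gamma(g_t^{-1}))=\varphi(g_t^{-1})=\psi(g^2g_t^{-1})\le\psi(g).$$

Since $g_t\le1+t$, it follows that

$$
\begin{aligned}
\frac1{1+t}\sum_j\|g_tc_j\zeta-c_jg\zeta\|_2^2
&\le\sum_j\|g_t^{1/2}c_j\zeta-g_t^{-1/2}c_jg\zeta\|_2^2\\
&=\psi(\Gamma(g_t))-2\psi(g)+\varphi(\Gamma(g_t^{-1}))\\
&\le\psi(\Gamma(g))-\psi(g)+t\psi(1).
\end{aligned}
$$

Letting $t\to0$ gives

$$d^2\le\psi(\Gamma(g))-\psi(g).\tag{2.4}$$

As $\delta\le1$, (2.3) and (2.4) yield $d^2\le4\sqrt\delta+2\sqrt\delta\,d$. Thus

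$$d\le\sqrt\delta+(\delta+4\sqrt\delta)^{1/2}\le4\delta^{1/4}.$$

Finally, $\kappa(c_j)=\|gr_j-[g,c_j]\zeta\|_2\le\sqrt\delta+d\le5\delta^{1/4}$. ∎

Passing to positive parts is the classical way to construct invariant means and hypertraces. Here we normalize by the operator $g$ instead of a scalar, which keeps the restriction to $N$ equal to $\varphi$. The computation behind (2.4) is suggested by Alberti's variational formula for the transition probability [Al].

## 3. A finite identity for non-injective von Neumann algebras

**Proposition 3.1.** *Let $M\subset B(H)$ be a non-injective von Neumann algebra with a cyclic unit vector $\xi$. Let $\omega$ be the projection onto $\mathbb C\xi$, and let $q\in M$ be the support of the vector state of $\xi$. Let $B$ be a C\*-subalgebra of $qMq$ containing $q$. Assume that either*

*(i) $B=qMq$, or*

*(ii) $B$ is weakly dense in $qMq$, and the vector state of $\xi$ is tracial on $qMq$.*

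*Then there are $a_1,\dots,a_n\in B$ and $T_1,\dots,T_n\in B(H)$ such that*

$$\sum_{k=1}^n\operatorname{Tr}\big([a_k,\omega]\,\Phi(T_k)\big)=1\qquad\text{for every }\Phi\in\mathcal P(M').\tag{3.1}$$

*Proof.* Put $N=M'$, and let $\varphi$ be the vector state of $\xi$ on $N$. Let $K=qH=\overline{N\xi}$. Since $\xi$ is separating for $N$, restriction to $K$ is an isomorphism of $N$ onto a von Neumann algebra $N_K$. Its commutant on $K$ is $qMq$, and $\xi$ is cyclic and separating for both algebras.

Let $J$ be the modular conjugation on $K$. The map $\theta(z)=J(z|_K)J$ is a conjugate-linear \*-isomorphism from $N$ onto $qMq$, and $\theta(z)\xi=Jz\xi$.

Call $(a,x,y)\in B\times N\times N$ a *matched triple* if

$$a\xi=x\xi,\qquad a^*\xi=y\xi .$$

Then $(a^*,y,x)$ is also matched, and

$$L_{x,y}(\omega)=[a,\omega].\tag{3.2}$$

Call a finite family $\mathbf c=(c_j)$ in $N$ *balanced* if $\sum c_j^*c_j=1$ and there are $b_j\in B$ with $b_j\xi=c_j\xi$ and $\sum b_j^*b_j=q$. In that case $c_j[b_j^*,\omega]=b_j^*b_j\omega-c_j\omega c_j^*$, so

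$$L_{\mathbf c}(\omega)=-\sum_jc_j[b_j^*,\omega].\tag{3.3}$$

The right side annihilates $N$ under the trace pairing, since each $b_j^*$ commutes with $N$. Hence balanced families are stationary for $\varphi$. Let $\mathcal V\subset N$ be the linear span of all members of balanced families.

**Step 1.** *The first entries of matched triples are weakly dense in $qMq$. Moreover, $x,y\in\mathcal V$ for every matched triple $(a,x,y)$.*

By symmetry, for the second statement it suffices to treat $x$.

In case (ii), (F2) shows that each $a\in B$ lies in the matched triple $(a,\theta^{-1}(a^*),\theta^{-1}(a))$. This is the only matched triple with first entry $a$, since $\xi$ is separating for $N$. Its second entry $x$ depends linearly on $a$. If $a$ is unitary in $B$, then the one-element family $(x)$ is balanced. Unitaries span $B$, so the claim follows.

In case (i), $\theta(z)$ is the first entry of a matched triple whenever $Jz\xi$ and $Jz^*\xi$ lie in $N\xi$. So density follows from (F2).

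Now let $(a,x,y)$ be matched. After multiplying by a positive scalar, assume $\|a\|,\|x\|\le\frac12$. Put

$$c_1=x,\qquad c_2=\theta^{-1}(a),\qquad s=(1-c_1^*c_1-c_2^*c_2)^{1/2}.$$

The element $s\in N$ is invertible, so $s\xi$ is cyclic for $qMq$ on $K$. By (F2) there is $\eta=J\eta\in K$ that induces the same functional on $qMq$ as $s\xi$. The map $bs\xi\mapsto b\eta$, for $b\in qMq$, extends to an isometry of $K$ commuting with $qMq$. It is therefore the restriction of an isometry $v\in N$.

Put $c_3=vs$. Then $\sum_{j=1}^3c_j^*c_j=1$ and $c_3\xi=\eta$. Set

$$(b_1,b_2,b_3)=(\theta(c_2),\theta(c_1),\theta(c_3)).$$

Then $\sum b_j^*b_j=\theta(1)=q$, and

$$b_1\xi=a\xi=c_1\xi,\qquad b_2\xi=Jx\xi=Ja\xi=c_2\xi,\qquad b_3\xi=J\eta=c_3\xi .$$

So $(c_1,c_2,c_3)$ is balanced and $x\in\mathcal V$. (For matrices, this way of completing a family appears in [GCDK].)

Let $\mathcal L$ consist of the operators $L_{x,y}$ for matched triples $(a,x,y)$ and the operators $L_{\mathbf c}$ for balanced families $\mathbf c$.

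**Step 2.** *There are $L_1,\dots,L_r\in\mathcal L$ and $\varepsilon>0$ such that $\sum_k\|L_k(h)\|_1\ge\varepsilon$ for every $h\in S_1(H)$ representing $\varphi$.*

Suppose not. Then there is a net $(h_i)$ of operators representing $\varphi$ with $\|L(h_i)\|_1\to0$ for every $L\in\mathcal L$. We have

$$L_{\mathbf c}(h^*)=L_{\mathbf c}(h)^*,\qquad L_{x,y}(h^*)=-L_{y,x}(h)^*,$$

so we may replace each $h_i$ by its real part.

Apply Lemma 2.1 to $h_i$ to obtain $\rho_i$ and $\kappa_i$. By part (b), $\kappa_i\to0$ pointwise on $\mathcal V$. By part (a) and Step 1, $\|x\rho_i-\rho_iy^*\|_1\to0$ for every matched triple.

The functionals $\operatorname{Tr}(\rho_i\,\cdot)$ are states on $B(H)$. Let $\Omega$ be a weak\* cluster point. Then $\Omega|_N=\varphi$, and for every matched triple

$$\Omega(Tx)=\Omega(y^*T)\qquad(T\in B(H)).\tag{3.4}$$

For $z,w\in N$, Cauchy–Schwarz gives $|\Omega(w^*Tz)|\le\|T\|\,\|z\xi\|\,\|w\xi\|$. So there is a linear contraction $E:B(H)\to B(K)$ with

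$$\langle E(T)z\xi,w\xi\rangle=\Omega(w^*Tz)\qquad(z,w\in N).$$

For $T\in N$ we have $E(T)=T|_K$. If $(a,x,y)$ is matched, then $az\xi=zx\xi$ and $a^*w\xi=wy\xi$. By (3.4),

$$\langle E(T)az\xi,w\xi\rangle=\Omega(w^*Tzx)=\Omega(y^*w^*Tz)=\langle E(T)z\xi,a^*w\xi\rangle .$$

Thus $E(T)$ commutes with $a$. By Step 1 it commutes with $qMq$, so $E(T)\in N_K$. Composing $E$ with the isomorphism $N_K\cong N$ gives a norm-one projection of $B(H)$ onto $N$. By (F3), $M=N'$ is injective, a contradiction.

**Step 3.** *The identity.*

Let $N_\perp\subset S_1(H)$ be the preannihilator of $N$. The operators representing $\varphi$ form the affine space $\omega+N_\perp$. By Step 2, the point $(L_k(\omega))_k\in S_1(H)^r$ has positive distance from the subspace $\{(L_k(h))_k:h\in N_\perp\}$.

By Hahn–Banach there are $R_1,\dots,R_r\in B(H)$ such that the functional

$$h\mapsto\sum_k\operatorname{Tr}(L_k(h)R_k)$$

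vanishes on $N_\perp$ and equals $1$ at $\omega$. Let $L_k^t$ be the transpose of $L_k$ for the trace pairing. Then $S=\sum_kL_k^t(R_k)$ lies in $(N_\perp)^\perp=N$, and $\operatorname{Tr}(\omega S)=1$.

Let $\Phi\in\mathcal P(N)$. Then $\Phi(S)=S$. Each $L_k^t$ is a finite sum of two-sided multiplications by elements of $N$, so it commutes with $\Phi$. Therefore

$$1=\operatorname{Tr}(\omega\,\Phi(S))=\sum_k\operatorname{Tr}\big(L_k(\omega)\,\Phi(R_k)\big).$$

By (3.2) and (3.3), each $L_k(\omega)$ is a finite sum of terms $z[a,\omega]$ with $z\in N$ and $a\in B$. Since

$$\operatorname{Tr}\big(z[a,\omega]\,\Phi(R)\big)=\operatorname{Tr}\big([a,\omega]\,\Phi(Rz)\big),$$

we obtain (3.1), with data that do not depend on $\Phi$. ∎

## 4. Three commutators

**Proposition 4.1.** *Let $A\subset B(H)$ be a nonzero nondegenerate C\*-algebra such that $M=A''$ is a factor. Suppose that the support of every nonzero positive element of $A$ is an infinite projection of $M$. Then for all $x\in M$ and $\rho\in S_1(H)$ there are $a_0,b,c\in A$ and $\sigma_0,\sigma_1,\sigma_2\in S_1(H)$ such that*

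$$[x,\rho]=[a_0,\sigma_0]+[b,\sigma_1]+[c,\sigma_2].$$

We iterate Kaplansky's theorem, as in the proof of Kadison's transitivity theorem, to expand $[x,\rho]$ as a rapidly convergent series. We then store all the coefficients in orthogonal pieces of two elements of $A$, a device familiar from the generator problem. The cost of recovering the $n$-th coefficient is fixed before the series is chosen.

*Proof.* **Step 1: orthogonal pieces and their costs.** Since $M$ contains an infinite projection, $A$ is infinite-dimensional. So it contains a self-adjoint element $a_0$ with infinite spectrum. Choose pairwise disjoint open intervals $I_n\subset\mathbb R\setminus\{0\}$, for $n\ge1$, each meeting the spectrum of $a_0$.

Choose $f_n,F_n\in C_c^\infty(I_n)$ with values in $[0,1]$ such that $f_n=1$ on some open interval meeting the spectrum, and $F_nf_n=f_n$. Put $g_n=f_n(a_0)$ and $d_n=F_n(a_0)$. These are positive contractions in $A$, and

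$$g_md_ng_l=\begin{cases}g_n^2&\text{if }m=l=n,\\0&\text{otherwise.}\end{cases}\tag{4.1}$$

The element $g_n$ acts as the identity on some nonzero positive element of $C^*(a_0)$. By hypothesis there is therefore an infinite projection $p_n\in M$ with $g_np_n=p_n$.

Write $F_n(\lambda)=\int_{\mathbb R}\widehat F_n(t)e^{it\lambda}\,dt$, where $\widehat F_n$ is a Schwartz function. Define a bounded operator $W_n$ on $S_1(H)$ by

$$W_n(\sigma)=i\int_{\mathbb R}\widehat F_n(t)\int_0^te^{isa_0}\sigma e^{i(t-s)a_0}\,ds\,dt .$$

The derivative in $s$ of the inner integrand is $i[a_0,e^{isa_0}\sigma e^{i(t-s)a_0}]$. Hence

$$[d_n,\sigma]=[a_0,W_n(\sigma)].\tag{4.2}$$

Set $C_n=4^n(1+\|W_n\|)$.

**Step 2: density.** We claim that for each $n$ the set

$$\mathcal G_n=\{b'g_n^2c':\ b',c'\in A,\ \|b'\|,\|c'\|\le1\}$$

is strong\* dense in the unit ball of $M$.

Let $z\in M$ be a contraction and $p\in M$ a $\sigma$-finite projection. By (F4) there is $v\in M$ with $v^*v=p$ and $vv^*\le p_n$. Then $zp=(zv^*)g_n^2v$. Multiplication is jointly strong\* continuous on bounded sets, so (F5) puts $zp$ in the closure of $\mathcal G_n$. The $\sigma$-finite projections form an increasing net with supremum $1$. Thus $z$ lies in the closure too.

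**Step 3: a rapidly convergent series.** We may assume $\|x\|\le1$. Put $x_1=x$ and $\rho_1=\rho$. We construct contractions $x_n\in M$, operators $\rho_n\in S_1(H)$ and elements $a_n\in\mathcal G_n$ such that

$$[x_n,\rho_n]=[a_n,\rho_n]+[x_{2n},\rho_{2n}]+[x_{2n+1},\rho_{2n+1}]\qquad(n\ge1),\tag{4.3}$$

$$\|\rho_m\|_1\le2^{-m}/C_m\qquad(m\ge2).\tag{4.4}$$

Suppose $x_n$ and $\rho_n$ have been defined. For $a\in\mathcal G_n$, take the polar decomposition $y=v|y|$ of the contraction $y=\frac12(x_n-a)$. Put $s=v|y|^{1/2}$ and $t=|y|^{1/2}$. These are contractions in $M$, and

$$[x_n-a,\rho_n]=2[st,\rho_n]=[s,2t\rho_n]+[t,2\rho_ns].$$

By Step 2 we can let $a\to x_n$ strong\*. Since $t^*t=|y|$ and $ss^*=|y^*|$, both $t$ and $s^*$ tend to $0$ strongly. Consequently $\|t\rho_n\|_1\to0$ and $\|\rho_ns\|_1\to0$. We can therefore choose $a_n=a$ so that

$$(x_{2n},\rho_{2n})=(s,\,2t\rho_n),\qquad(x_{2n+1},\rho_{2n+1})=(t,\,2\rho_ns)$$

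satisfy (4.4). This completes the recursion.

Summing (4.3) over $1\le n\le r$ gives

$$[x,\rho]=\sum_{n=1}^r[a_n,\rho_n]+\sum_{m=r+1}^{2r+1}[x_m,\rho_m].$$

The last sum tends to $0$ in trace norm by (4.4). Hence

$$[x,\rho]=\sum_{n\ge1}[a_n,\rho_n],\qquad\sum_{n\ge1}C_n\|\rho_n\|_1<\infty.\tag{4.5}$$

**Step 4: summing the series.** For $n\ge1$ write $a_n=b_ng_n^2c_n$ with contractions $b_n,c_n\in A$. Define elements of $A$ by

$$b=\sum_{n\ge1}2^{-n}b_ng_n,\qquad c=\sum_{n\ge1}2^{-n}g_nc_n .$$

By (4.1), $a_n=4^nbd_nc$. Therefore

$$[a_n,\rho_n]=4^n\big([d_n,c\rho_nb]+[b,d_nc\rho_n]+[c,\rho_nbd_n]\big).$$

By (4.2) and (4.5), the proposition holds with the absolutely convergent sums

$$\sigma_0=\sum_n4^nW_n(c\rho_nb),\qquad\sigma_1=\sum_n4^nd_nc\rho_n,\qquad\sigma_2=\sum_n4^n\rho_nbd_n.$$

∎

## 5. Proofs of the theorems

### Proof of Theorem C

If $A$ is nuclear, then for every nondegenerate representation $\pi$, (F3) gives a map $\Phi\in\mathcal P(\pi(A)')$ with range $\pi(A)'$. For this map the left side of (1.1) is zero.

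Suppose $A$ is not nuclear. We first recall why it has a non-injective factor representation. There are a C\*-algebra $C$ and an irreducible representation of $A\otimes_{\max}C$ that does not factor through $A\otimes_{\min}C$. This representation is the product of commuting nondegenerate representations $\pi_0$ of $A$ and $\pi_1$ of $C$. By irreducibility, $M=\pi_0(A)''$ is a factor. If $M$ were injective, the product representation would be continuous for the minimal norm, by (F3). So $M$ is not injective.

Put $A_0=\pi_0(A)$. Since $M$ is a factor, the GNS representation of any normal state of $M$ is faithful and normal. In each case below we identify $M$ with its image in such a representation, and $\pi$ denotes the resulting representation of $A$.

*Case 1: some nonzero positive $g\in A_0$ has finite support projection $q$.* The finite factor $qMq$ has a faithful normal tracial state $\tau$. Use the GNS representation of the state $x\mapsto\tau(qxq)$, whose support is $q$.

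The algebra $B=\overline{gA_0g}+\mathbb Cq$ is weakly dense in $qMq$, because it contains $g^{1/n}A_0g^{1/n}$ for all $n$ and $g^{1/n}\to q$ strongly. Proposition 3.1(ii) gives (3.1) with $a_k\in B$. Since $[q,\omega]=0$, we may take $a_k\in A_0$.

*Case 2: every nonzero positive element of $A_0$ has infinite support.* Use the GNS representation of any normal state. Proposition 3.1(i) gives (3.1) with $a_k\in M$. By Proposition 4.1, each $[a_k,\omega]$ is a sum of three commutators of elements of $A_0$ with trace-class operators.

In both cases, after relabelling, we have a finite identity

$$\sum_k\operatorname{Tr}\big([\pi(a_k),\sigma_k]\,\Phi(T_k)\big)=1\qquad(\Phi\in\mathcal P(\pi(A)'))$$

with $a_k\in A$. Since $\operatorname{Tr}([a,\sigma]X)=-\operatorname{Tr}(\sigma[a,X])$, changing the signs of the $\sigma_k$ gives (1.1). ∎

From now on we omit $\pi$ from products of operators.

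**Lemma 5.1.** *Let $A$ be a C\*-algebra. Suppose that for every nondegenerate representation $\pi:A\to B(H)$ there is a net $(\Phi_i)$ in $\mathcal P(\pi(A)')$ with*

$$\|\,b\,[a,\Phi_i(T)]\,\|\to0\qquad(a,b\in A,\ T\in B(H)).$$

*Then $A$ is nuclear.*

*Proof.* Otherwise (1.1) holds for some $\pi$. By nondegeneracy, (F6) applies to the right $A$-module $S_1(H)$. So $\sigma_k=\sigma_k'b_k$ with $\sigma_k'\in S_1(H)$ and $b_k\in A$. The left side of (1.1), evaluated at $\Phi_i$, then tends to $0$, a contradiction. ∎

### A test derivation

Fix a nondegenerate representation $\pi:A\to B(H)$. The space of bounded linear maps on $B(H)$ is the dual of $B(H)\widehat\otimes S_1(H)$ under the pairing

$$\langle\Psi,T\otimes\sigma\rangle=\operatorname{Tr}(\sigma\Psi(T)).$$

It is a dual Banach $A$-bimodule for the actions $(a\Psi)(T)=a\Psi(T)$ and $(\Psi a)(T)=\Psi(T)a$.

Let $X_\pi$ be the set of bounded $\pi(A)'$-bimodule maps $\Psi$ on $B(H)$ with $\Psi(1)=0$. This is a weak\*-closed submodule, and hence is itself a dual Banach $A$-bimodule. The formula

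$$D_\pi(a)(T)=[a,T]$$

defines a bounded derivation $D_\pi:A\to X_\pi$. For every $\Psi\in X_\pi$ we have $\mathrm{id}-\Psi\in\mathcal P(\pi(A)')$.

### Proof of Theorem A

The implication (1)⇒(2) is Haagerup's theorem [Ha]. The implications (2)⇒(3)⇒(4) are immediate, and (2)⇒(5) holds because an amenable algebra has a bounded approximate diagonal. Also (5)⇒(6), since $A\odot A$ is dense in $A\widehat\otimes A$ and the projective norm dominates $\|\cdot\|_h$.

It remains to verify the hypothesis of Lemma 5.1 under (4) and under (6). Fix $\pi$.

(4)⇒(1). Write $D_\pi(a)=\lim_i(a\Psi_i-\Psi_i'a)$ with $\Psi_i,\Psi_i'\in X_\pi$. Put $\Phi_i=\mathrm{id}-\Psi_i$ and $\Phi_i'=\mathrm{id}-\Psi_i'$. Then $a\Phi_i(T)-\Phi_i'(T)a\to0$ in norm for all $a$ and $T$. Hence

$$b[a,\Phi_i(T)]=\big(ba\,\Phi_i(T)-\Phi_i'(T)\,ba\big)-\big(b\,\Phi_i(T)-\Phi_i'(T)\,b\big)a\longrightarrow0 .$$

(6)⇒(1). For $m=\sum x_j\otimes y_j$ put $m\#T=\sum x_jTy_j$. Then $\|m\#T\|\le\|m\|_h\|T\|$. Let $u_i=\mu(m_i)$. Since $\|au_i-u_ia\|\le\|am_i-m_ia\|_h$, we also have $au_i\to a$ for all $a\in A$. Define

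$$\Phi_i(T)=m_i\#T+(1-u_i)T .$$

Then $\Phi_i\in\mathcal P(\pi(A)')$, and

$$b[a,\Phi_i(T)]=b\big((am_i-m_ia)\#T\big)+ba(1-u_i)T-b(1-u_i)Ta\longrightarrow0.$$

∎

### Proof of Theorem B

Injective von Neumann algebras are Connes-amenable [Ru, Chapter 6], which gives one direction.

Conversely, let $M$ be approximately Connes-amenable, and let $\pi$ be the GNS representation of a normal state. Since $\pi$ is normal, $X_\pi$ is a normal dual $M$-bimodule and $D_\pi$ is weak\*-continuous. So $D_\pi(a)=\lim_i(a\Psi_i-\Psi_ia)$ for a net $(\Psi_i)$ in $X_\pi$.

The maps $\Phi_i=\mathrm{id}-\Psi_i$ lie in $\mathcal P(\pi(M)')$, and $\|[a,\Phi_i(T)]\|\to0$ for all $a\in M$ and $T\in B(H)$. This rules out (3.1). By Proposition 3.1(i), $\pi(M)$ is injective.

Each such $\pi(M)$ is isomorphic to $Mz$, where $z$ is the central support of the state. A maximal orthogonal family of these central supports has sum $1$. Thus $M$ is a direct product of injective algebras, and so is injective. ∎

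## 6. Consequences

Ghahramani and Loy [GL16] studied how approximate amenability of $A$ and $B$ relates to that of $A\widehat\otimes B$ and $A^\#\widehat\otimes B^\#$, where $\#$ denotes unitization. For C\*-algebras all these properties coincide.

**Corollary 6.1.** *Let $A$ be a nonzero C\*-algebra.*

*(a) If $A\widehat\otimes B$ is approximately amenable for some nonzero Banach algebra $B$, then $A$ is nuclear.*

*(b) If $B$ is a nonzero C\*-algebra, the following are equivalent:*

1. *$A$ and $B$ are approximately amenable;*
2. *$A\widehat\otimes B$ is approximately amenable;*
3. *$A^\#\widehat\otimes B^\#$ is approximately amenable;*
4. *$A\otimes_{\min}B$ is approximately amenable.*

*In that case all these algebras are amenable.*

*Proof.* (a) It is shown in [GL16, §3] that approximate amenability of $A\widehat\otimes B$, with $B\ne0$, makes $A$ approximately semi-amenable. Apply Theorem A.

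(b) Under (1), $A$ and $B$ are nuclear and amenable by Theorem A. Amenability passes to unitizations and to projective tensor products [Jo, Proposition 5.4], and nuclearity passes to minimal tensor products. So all the listed algebras are amenable.

Conversely, (2)⇒(1) follows from (a), and (3)⇒(1) holds for all Banach algebras [GL16, §2]. Under (4), $A\otimes_{\min}B$ is nuclear by Theorem A. The identity maps of $A$ and $B$ factor through it by completely positive contractions, using slice maps. So $A$ and $B$ have the completely positive approximation property and are nuclear. ∎

The next corollary removes the type I hypothesis from [Zh25].

**Corollary 6.2.** *A von Neumann algebra is approximately amenable as a Banach algebra if and only if it is a finite direct sum of matrix algebras over commutative von Neumann algebras.*

*Proof.* These are exactly the von Neumann algebras that are nuclear as C\*-algebras [Wa]. Apply Theorem A. ∎

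Finally, Theorem C has an intrinsic form. It is an analogue of Tarski's theorem that a non-amenable group has a finite paradoxical decomposition.

**Corollary 6.3.** *A unital C\*-algebra $A$ is not nuclear if and only if there are $f\in A^*$ with $f(1)=1$, elements $a_1,\dots,a_n\in A$, and bounded bilinear forms $V_1,\dots,V_n$ on $A$ such that*

$$f(xy)=\sum_{k=1}^n\big(V_k(a_kx,y)-V_k(x,ya_k)\big)\qquad(x,y\in A).$$

*Proof.* If $A$ is nuclear, evaluating such an identity on an approximate diagonal gives $1=0$.

If $A$ is not nuclear, take the data in (1.1) and put

$$V_k(x,y)=\operatorname{Tr}(\sigma_kxT_ky),\qquad f(z)=\sum_k\operatorname{Tr}(\sigma_k[a_k,zT_k]).$$

The choice $\Phi=\mathrm{id}$ gives $f(1)=1$. The choice $\Phi(T)=xTy+(1-xy)T$ then gives the required identity. ∎
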